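\documentclass[11pt,a4paper]{article}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\def\R{\mathbb R}\def\Z{\mathbb Z}\def\T{\mathbb T}\def\E{\mathbb E}
\def\cP{\mathcal P}\def\cS{\mathcal S}
\def\eps{\varepsilon}\def\les{\lesssim}\def\ges{\gtrsim}
\DeclareMathOperator{\MA}{MA}\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\dist}{dist}
\newcommand{\step}[1]{\medskip\noindent{\sc Step #1.}}

\begin{document}
\title{Liouville theorems for the Monge-Amp\`ere equation\\ with aperiodic data}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We classify entire convex solutions of $\det D^2u=\mu$ for measures $\mu$ which resemble the Lebesgue measure only after averaging. For every stationary ergodic random measure of unit intensity, the solutions of at most quadratic growth are almost surely in bijection with the convex quadratic polynomials solving $\det D^2u=1$. For almost periodic, quasi-periodic and Poisson data we describe all solutions, with no growth condition. This takes the Liouville theorem of Caffarelli and Li beyond periodic data. The proofs rest on a harmonic approximation of the difference of two solutions, valid for arbitrary measures, and on its iteration over scales.
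\end{abstract}

\tableofcontents

\section{Introduction}

By the theorem of J\"orgens, Calabi and Pogorelov \cite{Jo,Ca,Po}, a convex solution of $\det D^2u=1$ on $\R^d$ is a quadratic polynomial. Caffarelli and Li \cite{CL04} showed that for a periodic right-hand side it is a quadratic polynomial plus a periodic function. Our purpose is to remove periodicity, by adapting the large-scale regularity method of Goldman, Huesmann and Otto \cite{GHO}.

We begin with the consequence of our results which is easiest to state. Throughout, $d\ge2$, $\cP$ is the set of positive definite symmetric matrices of determinant one, $q_A(x):=\frac12x\cdot Ax$ and $q:=q_I$.

\begin{corollary}\label{cor}
Let $F\in C^\infty(\T^m)$ be positive with mean one, and let $M$ be a real $m\times d$ matrix with $M^tk\neq0$ for $k\in\Z^m\setminus\{0\}$. For every $A\in\cP$ there is a smooth matrix field $\Psi_A$ on $\T^m$ with mean $A$ such that $x\mapsto\Psi_A(Mx)$ is the Hessian of a convex solution of
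\[
\det D^2u=F(Mx)\quad\text{in }\R^d,
\]
and every convex solution arises in this way. If $|M^tk|\ge c|k|^{-\tau}$ for some $c,\tau>0$ and all $k\ne0$, then every convex solution has the form
\begin{equation}\label{qp}
u(x)=q_A(x)+\text{\rm affine function}+\varphi_A(Mx),\qquad\varphi_A\in C^\infty(\T^m).
\end{equation}
\end{corollary}

There is no smallness condition on $F-1$ and no growth condition on $u$. The first assertion needs no arithmetic condition either. For \eqref{qp} some such condition is unavoidable, as one sees from data depending on one variable.

We turn to rough data. For a Radon measure $\mu\ge0$, let $\cS=\cS(\mu)$ be the set of convex $u:\R^d\to\R$ whose Monge-Amp\`ere measure $\MA(u)=|\partial u(\cdot)|$ equals $\mu$. We always regard solutions \emph{modulo affine functions}, with the topology of locally uniform convergence. Our first main result is the random counterpart of the Caffarelli--Li theorem.

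\begin{theorem}\label{th:erg}
Let $\mu$ be a stationary ergodic random measure with $\E\mu([0,1)^d)=1$. Almost surely the following holds. For every $A\in\cP$ there is exactly one $u_A\in\cS(\mu)$ with $u_A=q_A+o(|x|^2)$, and every $u\in\cS(\mu)$ with $u=O(|x|^2)$ is one of the $u_A$.
\end{theorem}

We assume no mixing, no further moment and no density. By uniqueness, $D^2u_A$ is a translation-equivariant function of $\mu$.

To dispense with the growth condition we need an affinely natural hypothesis. For an invertible matrix $T$, let $r(T):=|T^{-1}|^{-1}$ be the inradius of the ellipsoid $TB_1$ and put
\[
u_T(x):=|\det T|^{-2/d}u(Tx),\qquad \mu_T(O):=|\det T|^{-1}\mu(TO),
\]
so that $\MA(u)=\mu$ implies $\MA(u_T)=\mu_T$. The hypothesis is
\begin{equation}\label{U}
\mu_T\rightharpoonup dx\qquad\text{as }r(T)\to\infty .
\end{equation}
Fix a smooth radial $\eta$ of integral one, positive in $B_1$ and zero outside. We call $u$ \emph{balanced on} $TB_1$ if $\int\eta D^2u_T$ is a multiple of the identity. For instance, $q_A$ is balanced exactly on its own sublevel sets. Ellipsoids are always centered at the origin.

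\begin{theorem}\label{th:det}
Assume \eqref{U}. There is $R_0$ such that:
\begin{itemize}
\item[(i)] For every ellipsoid containing $B_{R_0}$, exactly one $u\in\cS$ is balanced on it.
\item[(ii)] For every $R\ge R_0$, this defines a homeomorphism from the ellipsoids of inradius $R$ onto $\cS$. In particular $\cS$ is homeomorphic to $\R^{d(d+1)/2-1}$.
\item[(iii)] Every $u\in\cS$ satisfies $u=|x|^{2+o(1)}$. If $u,v\in\cS$ and $u-v=O(|x|^{2-\alpha})$ for some $\alpha>0$, then $u-v$ is affine.
\end{itemize}
\end{theorem}

Under \eqref{U} alone the Hessian may drift from scale to scale. The drift is controlled by
\[
D(T):=\inf_{\kappa\in\R}\ \sup\Big\{\int\zeta\,(d\mu_T-\kappa\,dx)\ :\ \zeta\in C_c(B_1),\ \operatorname{Lip}\zeta\le1\Big\}.
\]

\begin{theorem}\label{th:dini}
There is $\gamma_0=\gamma_0(d)\in(0,1)$ with the following property. Assume \eqref{U} and that, uniformly over sequences with $2T_kB_1\subset T_{k+1}B_1$,
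\begin{equation}\label{Dini}
\sum_{k\ge0}D(T_k)^{\gamma_0}\to0\qquad\text{as }r(T_0)\to\infty .
\end{equation}
Then every $u\in\cS$ satisfies $u=q_{A(u)}+o(|x|^2)$ for some $A(u)\in\cP$, and $u\mapsto A(u)$ is a homeomorphism from $\cS$ onto $\cP$.
\end{theorem}

\begin{remark}\label{rem}\rm
(i) Hypothesis \eqref{U} holds whenever $R^{-d}\mu(x+[0,R)^d)\to1$ uniformly in $x$. This includes all nonnegative Bohr almost periodic densities of mean one.

(ii) If $\mu$ can be transported to $dx$ with bounded displacement, then \eqref{U} holds and $D(T)\les r(T)^{-1}$, so \eqref{Dini} holds too. Both hypotheses survive perturbation by a finite measure or by a bounded density of order $|x|^{-\alpha}$, $\alpha>0$. For periodic $\mu$, uniqueness forces $D^2u$ to be periodic, and we recover the periodic Liouville theorem.

(iii) Almost every realization of a unit Poisson process satisfies both hypotheses, see Section \ref{sec:ex}.

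(iv) We also show there that balls cannot replace ellipsoids in \eqref{U}, and that \eqref{Dini} cannot be dropped, even for smooth almost periodic data. We do not know the best $\gamma_0$, nor whether the growth condition in Theorem \ref{th:erg} can always be removed.
\end{remark}

All three theorems come from one local statement. We write $[g]_O$ for the distance in $L^\infty(O)$ from $g$ to the affine functions, and $[g]:=[g]_{B_1}$.

\begin{theorem}\label{th:harm}
There is $\gamma=\gamma(d)\in(0,1)$ with the following property. Let $A_0,A_1$ be symmetric with eigenvalues in $[\frac12,2]$, and let $u,v$ be convex in $B_1$ with
\[
\MA(u)=\MA(v),\qquad [u-q_{A_0}]\le\eps,\qquad[v-q_{A_1}]\le\eps,\qquad\eps\ll1 .
\]
Put $\bar a:=\int_0^1\cof((1-t)A_0+tA_1)\,dt$. Then there is $h$ with $\bar a:D^2h=0$ in $B_{1/2}$ and
\begin{equation}\label{harm}
\sup_{B_{1/2}}|v-u-h|\les\eps^\gamma\,[v-u].
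\end{equation}
\end{theorem}

The error in \eqref{harm} is proportional to $[v-u]$, however small this is compared with $\eps$. This homogeneity is what yields uniqueness.

\subsection{Strategy of the proofs}

In \cite{GHO}, building on \cite{GO}, the optimal transport between arbitrary measures close to the Lebesgue measure is approximated by a harmonic gradient, and a Campanato iteration carries this information across scales. The error there contains an additive term coming from the data. It therefore cannot separate two solutions with the same data. We keep the scheme, but run it on the difference of two solutions.

\subsubsection{The harmonic approximation theorem}
The difference $w=v-u$ solves $a:D^2w=0$, where $a$ is an average of cofactor matrices. The ellipticity of $a$ is not controlled at any point. However, $a$ is divergence free and weakly close to $\bar a$. The divergence structure gives a measure estimate, and the Alexandrov--Bakelman--Pucci (ABP) inequality turns it into H\"older continuity of $w$ above the scale $\sqrt\eps$. This is enough to replace $a$ by $\bar a$ in the identity $\int w\,a:D^2\zeta=0$.

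\subsubsection{The classification}
Under \eqref{U}, each solution is nearly quadratic on each of its large sections. If two solutions are balanced on the same ellipsoid, the harmonic approximation of their difference has almost no quadratic part there. The iteration then forces a nonaffine difference to grow faster than quadratically, which is impossible. Existence comes from a degree argument.

For Theorem \ref{th:erg} there is no rate to sum. Instead we derive from \eqref{harm} a large-scale $W^{2,p}$ estimate for differences. It allows us to chain stationary solutions in the parameter $A$ and obtain a continuous family with uniform asymptotics. The iteration shows that this family contains every solution of quadratic growth.

\subsection{Comparison with earlier work}

For smooth periodic data, existence is due to Li \cite{Li}. The Liouville theorem was proved for positive H\"older densities in \cite{CL04}, for densities bounded above and below by Li and Lu \cite{LL}, and for all periodic measures by Jin, Li, Tran and Tu \cite{JLTT}. Perturbations vanishing at infinity are treated in \cite{CL03,BLZ,TZ}. The argument of \cite{CL04} uses that second differences along periods are subsolutions of the linearized equation, and this has no analogue here. For general densities bounded above and below, Chou and Wang \cite{CW} constructed infinitely many entire solutions by a topological argument, of which Section \ref{sec:exist} is a variant. Huesmann and Sturm \cite{HS} constructed the stationary optimal transport from the Lebesgue measure to a Poisson process when its mean cost is finite. For the quadratic cost this requires $d\ge3$. We are not aware of an earlier classification for quasi-periodic, almost periodic or random data.

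Several ideas are borrowed. Deriving Liouville theorems from large-scale regularity goes back to Avellaneda and Lin \cite{AL}. The H\"older estimate in Section \ref{sec:harm} is a relative of the Harnack inequalities in \cite{CG,JLTT}. Its proof uses Moser's logarithmic test function \cite{Mo} and a Poincar\'e inequality in the gradient variable, as in \cite{Ma}. Proposition \ref{pr:camp} is a three-annulus argument in the manner of \cite{Si}. Proposition \ref{pr:CZ} is modelled on \cite{Caf,AD} and uses a Lipschitz minimal radius as in \cite{GNO}.

\section{Preliminaries}

\subsection{Notation}

Constants $c,C$, and those hidden in $\les$, $\sim$, $\ll$, depend only on $d$ unless stated otherwise. We write $\langle g\rangle$ for the distance in $L^\infty(B_1)$ from $g$ to the polynomials of degree at most two. We abbreviate $g_R:=g_{RI}$ and note that $(g_T)_S=g_{TS}$. We call $u$ \emph{$\eps$-flat in $T$} if $[u_T-q]\le\eps$. Summing the affine approximations over dyadic scales shows that $u=q_A+o(|x|^2)$ if and only if $[u_R-q_A]\to0$.

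A convex function is \emph{normalized} if $u\ge0=u(0)$, and its sections are then $S_h:=\{u<h\}$. For convex $g$, Poincar\'e's inequality gives $[g]_{B_{1/2}}\les\int\eta\Delta g$. If $g$ is normalized, then $g(x)\le g(x)+g(-x)-2g(0)$ gives $\sup_{B_r}g\le4[g]_{B_r}$.

\subsection{The Monge-Amp\`ere equation}

We use the following classical facts, see \cite{Fi,Gu,CNS}.
\begin{itemize}
\item[(F1)] $\MA$ is weakly continuous under locally uniform convergence, and $\MA(u+v)\ge\MA(u)+\MA(v)$. If $u\le v$ in a bounded open set $O$, with equality on $\partial O$, then $\MA(u)(O)\ge\MA(v)(O)$. If $\MA(u)\ge\MA(v)$ in $O$ and $u\le v$ on $\partial O$, then $u\le v$ in $O$.
\item[(F2)] If $O\subset B_1$ is convex and $u=0$ on $\partial O$, then $|u(x)|^d\les\dist(x,\partial O)\MA(u)(O)$.
\item[(F3)] On a ball, the Dirichlet problem with a finite measure and continuous boundary values has a unique convex solution. Solutions converge uniformly if the boundary values do and the measures converge weakly with bounded mass. For smooth boundary values and a smooth positive density the solution is smooth.
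\item[(F4)] If $O$ is bounded and convex, $u$ is constant on $\partial O$, and $\MA(u)=f$ is smooth and positive on $\bar O$, then $u$ is smooth in $O$. Its derivatives and $(D^2u)^{-1}$ obey interior bounds depending only on $\inf f$, the $C^k$ norms of $f$, and the inradius and diameter of $O$.
\item[(F5)] Every convex $u:\R^d\to\R$ with $\MA(u)=dx$ is a quadratic polynomial.
\end{itemize}

The next lemma is the one-step improvement for a single solution.

\begin{lemma}\label{lem:single}
Let $u$ be convex in $B_1$ with $[u-q]\ll1$. Let $\kappa\in[\frac12,2]$ and $D\ll1$ satisfy $|\int\zeta\,(d\MA(u)-\kappa\,dx)|\le D\operatorname{Lip}\zeta$ for $\zeta\in C_c(B_1)$. Then, with $\beta:=1/(d^2+3d+1)$,
\[
\langle u_{\theta B}\rangle\les\theta\langle u\rangle+\theta^{-2}D^\beta\qquad\text{for }0<\theta\le\tfrac1{16},\ B\in\cP,\ |B|\le2 .
\]
\end{lemma}

\begin{proof}
We may assume $\sup_{B_1}|u-q|\ll1$. Let $u^0$ solve $\MA(u^0)=\kappa$ in $B_{1/2}$ with boundary values $u$. Adding solutions with zero boundary values and using (F1) and (F2), we get $|u-u^0|\les\dist(\cdot,\partial B_{1/2})^{1/d}$.

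Put $3s:=\sup|u-u^0|$, and suppose that this value is positive and attained by $u^0-u$. The function $g:=(u^0+s(q-\frac18)-u-s)_+$ has $\max g\ge s$ and vanishes within distance $cs^d$ of $\partial B_{1/2}$. By convexity of $u$ and $u^0$, $\operatorname{Lip}g\les s^{-d}$, whence $\int g\ges s^{d^2+d+1}$. By (F1), $\MA(u)(\{g>t\})\ge(\kappa+s^d)|\{g>t\}|$ for $t>0$. Integration in $t$ gives $s^d\int g\le D\operatorname{Lip}g$, so $s\les D^\beta$. The case of $u-u^0$ is symmetric.

Since $u^0$ is close to $q$, (F4) bounds its derivatives in $B_{1/4}$. Let $P$ be a polynomial realizing $\langle u\rangle$. In $B_{1/4}$, $u^0-P$ solves a uniformly elliptic linear equation with smooth coefficients and constant right-hand side $\kappa-\det D^2P$. Testing with a bump function bounds this constant by $C\sup|u^0-P|$. Schauder estimates give $|D^3u^0|\les\langle u\rangle+D^\beta$ in $B_{1/8}$, and Taylor's formula concludes.
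\end{proof}

\subsection{Sections and blow-downs}

In this subsection we assume \eqref{U}. Fix $R_1$ such that $r(T)\ge R_1$ implies $\mu_T(B_1)\les1$ and $\mu_T(B_{1/(4d)}(y))\ges1$ for all $|y|\le1$. This radius and those chosen later depend on $\mu$ only through the speed of convergence in \eqref{U}.

\begin{lemma}\label{lem:sec}
Let $u$ be a normalized solution of $\MA(u)=\mu$ in an open convex set $\Omega\ni0$.
\begin{itemize}
\item[(a)] If $\Omega=\R^d$, all sections are bounded.
\item[(b)] If $B_{R_1}\subset S_h\Subset\Omega$, then $(1+c)S_{h/2}\subset S_h$, and there is $T$ with $TB_c\subset S_h\subset TB_1$ and $h\sim|\det T|^{2/d}$.
\item[(c)] Let $r(T)\ge2R_1$, $TB_1\subset\Omega$, $h:=\sup_{TB_1}u$, $H\ge2h$ and $S_H\Subset\Omega$. Then
\begin{equation}\label{growth}
u_T(x)\les[u_T](1+|x|)^C\quad\text{in }T^{-1}S_H .
\end{equation}
If $|e|=1$ and $\pm\Lambda Te\in S_h$, then
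\begin{equation}\label{thin}
\int\eta\,\partial_e^2u_T\les\Lambda^{-1}\int\eta\Delta u_T .
\end{equation}
If $u$ is balanced on $TB_1$, then $[u_T]\les1$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) Otherwise $u$ is nonincreasing in some unit direction $e$. Let $T$ act as $R_1$ on $e^\perp$ and as $L\ge R_1$ on $e$. On $B_{1/2}(e/2)$ we have $0\le u\circ T\le\sup_{B_{R_1}}u$. Hence $\MA(u\circ T)(B_{1/4}(e/2))$ is bounded independently of $L$. But it equals $|\det T|^2\mu_T(B_{1/4}(e/2))$, which tends to infinity with $L$.

(b) By John's lemma and $0\in S_h$, there is $T$ such that $O:=T^{-1}S_h$ lies in $B_1$ and contains a ball of radius $1/(2d)$. Then $r(T)\ge R_1$. Let $h':=h|\det T|^{-2/d}$. On the concentric ball of half the radius $|\nabla u_T|\les h'$, so $h'\ges1$. By (F2), $(h'-u_T)^d\les\dist(\cdot,\partial O)$. Thus $h'\sim1$, and $T^{-1}S_{h/2}$ is at distance $\ges1$ from $\partial O$. Both inclusions follow.

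(c) Since $TB_1\subset S_h$, (b) gives $(1+c)^jTB_1\subset S_{2^jh}$ as long as $2^jh\le H$. This proves \eqref{growth}. The same argument started from $TB_{1/2}$ gives
\[
\sup_{B_1}u_T\les\sup_{B_{1/2}}u_T\les\int\eta\Delta u_T .
\]
Next, $S_{2h}\supset S_h+cS_h\supset T(B_1+[-c\Lambda,c\Lambda]e)$. By convexity, $|\partial_eu_T|\les\Lambda^{-1}\sup_{B_1}u_T$ in $B_1$, and an integration by parts gives \eqref{thin}. If $u$ is balanced, \eqref{thin} forces $\Lambda\les1$ for every $e$. By (b), $|T^{-1}S_h|\les1$ and $h\les|\det T|^{2/d}$.
\end{proof}

\begin{lemma}\label{lem:blow}
For all $\eps,\Lambda>0$ and $K\ge1$ there is $R$ such that the following holds for normalized $u\in\cS$ and $r(T)\ge R$. If $[u_T]\le\Lambda$, then $\sup_{B_K}|u_T-q_A|\le\eps$ for some $A\in\cP$. If $u$ is balanced on $TB_1$, then $\sup_{B_K}|u_T-q|\le\eps$.
\end{lemma}

\begin{proof}
Along a sequence of counterexamples with $r(T)\to\infty$, the functions $u_T$ are locally bounded by Lemma \ref{lem:sec}. By (F1), \eqref{U} and (F5), a subsequence converges locally uniformly to some $q_A$, $A\in\cP$. In the balanced case $A$ is a multiple of $I$, so $A=I$.
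\end{proof}

For small $\theta$ and $\eps$, a \emph{$(\theta,\eps)$-chain} for $u$ is a sequence $(T_k)_{k\ge0}$ such that $u$ is $\eps$-flat in every $T_k$ and
\[
T_{k+1}=\theta^{-1}T_kG_k,\qquad G_k\in\cP,\quad|G_k-I|\le\eps .
\]

\begin{lemma}\label{lem:chain}
Given $\theta,\eps\ll1$, there are $\eps'>0$ and $R$ with the following property. If $u\in\cS$ is $\eps'$-flat in $T_0$ and $r(T_0)\ge R$, then $T_0$ starts a $(\theta,\eps)$-chain for $u$ with $G_k\to I$ and $[u_{T_k}-q]\to0$.
\end{lemma}

\begin{proof}
Suppose that $u$ is $\eps'$-flat in $T_k$ and $r(T_k)\ge2^kR$. Lemma \ref{lem:blow} gives $A\in\cP$ with $[u_{T_k}-q_A]_{B_{2/\theta}}\le\eps_k$, where $\eps_k\le\eps'$ for large $R$, and $\eps_k\to0$. Then $|A-I|\les\eps_k+[u_{T_k}-q]$. With $G_k:=A^{-1/2}$, the function $u$ is $\eps_k$-flat in $T_{k+1}$, and $r(T_{k+1})\ge2r(T_k)$.
\end{proof}

\section{The harmonic approximation result}\label{sec:harm}

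\begin{proof}[Proof of Theorem \ref{th:harm}]
We may assume that $[v-u]>0$ and that $|u-q_{A_0}|,|v-q_{A_1}|\le\eps$ in $B_1$. Let $w$ be $v-u$ minus its best affine approximation. By (F3), on $B_{9/10}$ the functions $u$ and $v$ are uniform limits of smooth solutions with a \emph{common} smooth positive right-hand side. It therefore suffices to treat such solutions on $B_{9/10}$, and to find $h$ with $|w-h|\les\eps^\gamma\sup_{B_{9/10}}|w|$ in $B_{1/2}$.

Set $u^t:=(1-t)u+tv$, $A_t:=(1-t)A_0+tA_1$, $U:=u^{1/2}$ and $\delta:=\sqrt\eps$. By convexity,
\begin{equation}\label{grad}
|\nabla u^t(x)-A_tx|\les\delta\quad\text{in }B_{4/5}.
\end{equation}
The matrix $a:=\int_0^1\cof D^2u^t\,dt$ is symmetric and divergence free, and
\begin{equation}\label{lin}
\nabla\cdot(a\nabla w)=a:D^2w=\det D^2v-\det D^2u=0 .
\end{equation}
The cofactor is monotone on positive matrices, and $2\min(t,1-t)D^2U\le D^2u^t\le2D^2U$. Hence $a\sim\cof D^2U$ as quadratic forms. From here on we use only that $w$ solves \eqref{lin}, so we may assume $\sup_{B_{9/10}}|w|=1$.

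\step{1} We claim that for balls $B_r(x_0)\subset B_{4/5}$ with $r\ge\delta$, and Lipschitz $g$ supported in $B_{3/4}$,
\begin{equation}\label{weak}
\int_{B_r(x_0)}\tr a\les r^d,\qquad\Big|\int g\,(a-\bar a)\Big|\les\delta\operatorname{Lip}g .
\end{equation}
Indeed, $\tr\cof D^2u^t\le\det(I+D^2u^t)$. The integral of the latter is the volume of the image of $B_r(x_0)$ under $x+\nabla u^t$, which is $\les r^d$ by \eqref{grad}.

Using this bound, an integration by parts and \eqref{grad}, we find
\[
\int g\,(\cof D^2u^t)(D^2u^t-A_t)=O(\delta\operatorname{Lip}g).
\]
Moreover $(\cof D^2u^t)D^2u^t=(\det D^2u^t)I$, and the substitution $y=\nabla u^t(x)$ gives
\[
\int g\det D^2u^t=\int g(A_t^{-1}y)\,dy+O(\delta\operatorname{Lip}g)=\det A_t\int g+O(\delta\operatorname{Lip}g).
\]
Multiplying by $A_t^{-1}$ and integrating in $t$ proves \eqref{weak}.

\step{2} We claim that for some $\alpha=\alpha(d)\in(0,1)$,
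\begin{equation}\label{holder}
|w(x)-w(x')|\les(|x-x'|+\delta)^\alpha\quad\text{in }B_{3/4}.
\end{equation}
Let $x_0\in B_{3/4}$ and $\delta\ll r\le1/500$. It is enough to show that the oscillation of $w$ on $B_r(x_0)$ is at most $1-c$ times its oscillation on $B_{22r}(x_0)$.

Put $m:=\det D^2U\,dx$, $B':=B_{5r}(\nabla U(x_0))$ and $O:=(\nabla U)^{-1}(B')$. By \eqref{grad}, $\nabla U$ maps $O$ diffeomorphically onto $B'$, and $B_{2r}(x_0)\subset O\subset B_{11r}(x_0)$. It pushes $m$ forward to the Lebesgue measure. Let $z$ be an affine function of $w$ with infimum $0$ and supremum $1$ on $B_{22r}(x_0)$. Replacing $z$ by $1-z$ if needed, we have $m(O\cap\{z\ge\frac12\})\ge\frac12m(O)$.

Let $0<s<\frac14$ and $Z:=\log(z+s)$. We test the equation for $z$ with $\chi^2/(z+s)$, where $\chi$ is a cutoff for $B_{11r}(x_0)$ in $B_{22r}(x_0)$. By \eqref{weak}, $\int_O\nabla Z\cdot a\nabla Z\les r^{d-2}$. In the variable $y=\nabla U(x)$, Cauchy--Schwarz yields
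\[
\int_{B'}|\nabla_yZ|\,dy=\int_O|(\cof D^2U)\nabla Z|\,dx\les\Big(\int_O\nabla Z\cdot a\nabla Z\int_O\tr a\Big)^{1/2}\les r^{d-1}.
\]
The function $(\log\frac12-Z)_+$ vanishes on half of $B'$. The $L^1$ Poincar\'e inequality thus gives
\begin{equation}\label{meas}
m(O\cap\{z<s\})\les r^d\big/\log\tfrac1{4s}.
\end{equation}

Now fix $x_1\in B_r(x_0)$, and let $\tilde U\ge0$ be $U$ minus its tangent plane at $x_1$. By \eqref{grad}, $\tilde U\ge r^2/8$ on $\partial B_r(x_1)$. So $g:=1-z/s-8\tilde U/r^2$ is nonpositive there, and $\{g>0\}\subset\{z<s\}$. Furthermore,
\[
a:D^2g\ge-Cr^{-2}\det D^2U,\qquad\det a\sim(\det D^2U)^{d-1}.
\]
The ABP inequality \cite[Th.~9.1]{GT} on $\{g>0\}\cap B_r(x_1)$ and \eqref{meas} give
\[
g(x_1)\les r\Big(\int_{\{g>0\}\cap B_r(x_1)}\frac{(r^{-2}\det D^2U)^d}{\det a}\Big)^{1/d}\les\big(\log\tfrac1{4s}\big)^{-1/d}.
\]
For a small $s=s(d)$ we obtain $g(x_1)\le\frac12$, that is, $z(x_1)\ge s/2$. This is the required decay of oscillation.

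\step{3} Let $w^\rho$ be the mollification of $w$ at scale $\rho\in[\delta,\frac1{20}]$. By \eqref{holder}, $|w-w^\rho|\les\rho^\alpha$ and $|\nabla w^\rho|\les\rho^{\alpha-1}$ in $B_{2/3}$. For $\zeta\in C_c^\infty(B_{2/3})$, \eqref{lin} gives $\int w\,a:D^2\zeta=0$. Hence, by \eqref{weak},
\[
\Big|\int w\,\bar a:D^2\zeta\Big|\le\Big|\int(w-w^\delta)(a-\bar a):D^2\zeta\Big|+\Big|\int w^\delta(a-\bar a):D^2\zeta\Big|\les\delta^\alpha\|\zeta\|_{C^3}.
\]
In particular $|\bar a:D^2w^\rho|\les\delta^\alpha\rho^{-d-3}$ in $B_{1/2}$. Let $h$ solve $\bar a:D^2h=0$ in $B_{1/2}$ with boundary values $w^\rho$. The maximum principle gives $|w-h|\les\rho^\alpha+\delta^\alpha\rho^{-d-3}$. We choose $\rho=\delta^{\alpha/(\alpha+d+3)}$.
\end{proof}

\section{Classification of entire solutions}

\subsection{The Campanato iteration}

The following statement requires no hypothesis on $\mu$.

\begin{proposition}\label{pr:camp}
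For every $\theta\ll1$ and every sufficiently small $\eps$, depending on $\theta$, the following holds. Let $u,v\in\cS$, let $(T_k)$ be a $(\theta,\eps)$-chain for $u$, and put $w:=v-u$ and $N_k:=[w_{T_k}]$.
\begin{itemize}
\item[(a)] If $k\ge1$ and $N_{k+1}\le\sqrt\eps$, then $|N_k-N_{k-1}|\le\frac14N_{k+1}$.
\item[(b)] Assume that $N_0\le\eps$ and that $\int\eta D^2w_{T_0}$ is a multiple of $I$. Assume also that, whenever $N_k\le1$, the function $w_{T_k}$ is within $\eps$ of a polynomial of degree at most two on $B_{2/\theta}$. Then $w$ is affine.
\end{itemize}
\end{proposition}

\begin{proof}
Let $k\ge0$ and $N_{k+1}\le\sqrt\eps$. Apply Theorem \ref{th:harm} to $u_{T_{k+1}}$ and $v_{T_{k+1}}$, with $A_0=A_1=I$. Let $P$ be the quadratic term in the Taylor expansion of the harmonic function $h$ at $0$. Then $\Delta P=0$, and $|D^2P|+\sup_{B_{1/4}}|D^3h|\les N_{k+1}$. The matrices $T_k$ and $T_{k-1}$ have the form $sT_{k+1}G$ with $s\in\{\theta,\theta^2\}$, $\det G=1$ and $|G-I|\les\eps$. Therefore
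\begin{equation}\label{two}
[w_{T_j}-P]\les(\theta+\theta^{-4}\eps^{\gamma/2})N_{k+1}\qquad\text{for }j\in\{k-1,k\},\ j\ge0 .
\end{equation}
This proves (a).

For (b), consider first \eqref{two} with $k=0$. The matrix $D^2P$ is then the trace-free part of $\int\eta D^2(P-w_{T_0})$, so $[P]\les[w_{T_0}-P]$. Thus
\begin{equation}\label{start}
N_1\le\sqrt\eps\quad\Longrightarrow\quad N_0\le\tfrac12N_1 .
\end{equation}
Quadratic forms are invariant under $g\mapsto g_R$, and $|G_k-I|\le\eps$. So the last assumption in (b) gives, for some $C_1\ge1$,
\begin{equation}\label{slow}
N_k\le1\quad\Longrightarrow\quad N_{k+1}\le N_k+C_1\eps .
\end{equation}
We show by induction that $N_k\le2C_1\eps$ and, if $k\ge1$, that $N_{k-1}\le\frac12N_k$. If this holds for $k$, then $N_{k+1}\le3C_1\eps\le\sqrt\eps$ by \eqref{slow}. By (a), or by \eqref{start} if $k=0$, we get $N_k\le\frac12N_{k+1}$. Inserting this into \eqref{slow} gives $N_{k+1}\le2C_1\eps$, which closes the induction.

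It follows that $N_k\le2^{-j}N_{k+j}\to0$ as $j\to\infty$. So $w$ is affine on every $T_kB_1$, and these sets exhaust $\R^d$.
\end{proof}

\subsection{Construction of balanced solutions}\label{sec:exist}

\begin{lemma}\label{lem:exist}
Assume \eqref{U} and $r(T)\ge2R_1$. Then some $u\in\cS$ is balanced on $TB_1$.
\end{lemma}

\begin{proof}
Fix a large $L$. For positive definite $A$ with $\tr A=1$, let $\Omega_A:=LTA^{-1/2}B_1\supset LTB_1$. Let $u^A$ solve $\MA(u^A)=\mu$ in $\Omega_A$ with zero boundary values. By (F3), the matrix
\[
J(A):=\int\eta D^2u^A_T\Big/\int\eta\Delta u^A_T
\]
has trace one and depends continuously on $A$. By \eqref{U} and (F3), $(u^A)_{LTA^{-1/2}}\to q-\frac12$ as $L\to\infty$, uniformly in $A$. After normalizing $u^A$, we thus find $H$ with
\[
\tfrac14\Omega_A\subset S_H\subset\tfrac12\Omega_A,\qquad h:=\sup_{TB_1}u^A\le H/2 .
\]
The inradius of $T^{-1}\Omega_A$ is at most $L\sqrt d$, so \eqref{growth} gives $h\ge c_LH$, with $c_L>0$ independent of $A$. By convexity, $S_h\supset\frac14c_L\Omega_A$.

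Let $e$ be a unit eigenvector for the smallest eigenvalue $\lambda$ of $A$. By \eqref{thin}, $e\cdot J(A)e\le C_L\sqrt\lambda$. Choose $\lamb da_L<1/d$ so small that $C_L\sqrt{\lambda_L}<1/d$. On the relative boundary of the compact convex set $\{A\ge\lambda_LI,\ \tr A=1\}$, the segment from $A$ to $J(A)$ then avoids $I/d$. By homotopy invariance of the degree, $J(A)=I/d$ for some $A$.

The corresponding $u^A$ is balanced on $TB_1$. By Lemma \ref{lem:sec}(c), $0\le u^A_T\les(1+|x|)^C$ on $B_{L/4}$. We let $L\to\infty$ along a subsequence.
\end{proof}

\subsection{Proof of Theorem \ref{th:det}}

\step{1} We prove (i). Existence is Lemma \ref{lem:exist}. Let $u,v$ both be balanced on $T_0B_1$, and fix $\theta,\eps$ as in Proposition \ref{pr:camp}. If $r(T_0)$ is large, Lemmas \ref{lem:blow} and \ref{lem:chain} provide a $(\theta,\eps)$-chain for $u$ starting at $T_0$, and $N_0\le\eps$. Whenever $N_k\le1$, we have $[u_{T_k}],[v_{T_k}]\le2$, so Lemma \ref{lem:blow} applies to both. By Proposition \ref{pr:camp}(b), $v-u$ is affine.

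\step{2} We prove (ii). Let $u\in\cS$ be normalized, let $\eps\ll1$, and let $R$ be large depending on $\eps$. Put $h:=\sup_{B_R}u$. The ellipsoid associated with $S_h$ in Lemma \ref{lem:sec}(b) has inradius $\sim R$. We apply Lemma \ref{lem:blow} on its $c$-dilate, which lies in $S_h$, and then make a bounded linear change of variables. This gives $T$ with
\begin{equation}\label{frame}
r(T)=R,\qquad\sup_{B_2}|u_T-q|\le\eps .
\end{equation}
For $G\in\cP$ in a small fixed neighborhood of $I$, set
\[
\lambda(G):=R/r(TG),\qquad J(G):=\int\eta(x)(D^2u_T)(\lambda(G)Gx)\,dx .
\]
The function $\lambda$ has Lipschitz constant $\les1$, and $\lambda(I)=1$. Moving derivatives onto $\eta$ shows that $J-I$ has Lipschitz norm $\les\eps$. Now $u$ is balanced on $\lambda(G)TGB_1$ if and only if
\[
G=(\det J(G))^{1/(2d)}J(G)^{-1/2}.
\]
By the contraction principle this equation has exactly one solution near $I$, and it depends continuously on $u$.

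There is no other ellipsoid $T'B_1$ of inradius $R$ on which $u$ is balanced. Indeed, $T'$ would satisfy \eqref{frame} by Lemma \ref{lem:blow}. Since $B_R$ touches $\partial(TB_1)$ from inside, \eqref{frame} implies $(1-C\eps)TB_1\subset S_h\subset(1+C\eps)TB_1$, and likewise for $T'$. So $T'B_1$ is among the ellipsoids just considered.

We have defined a continuous map from $\cS$ to the ellipsoids of inradius $R$. It is bijective by (i) and proper by Lemma \ref{lem:sec}(c), hence a homeomorphism. These ellipsoids are parametrized by $\cP\simeq\R^{d(d+1)/2-1}$.

\step{3} We prove (iii). By \eqref{frame}, $u$ has a chain as in Lemma \ref{lem:chain} for any $\theta\ll1$. Since $G_k\to I$, all singular values of $T_k$ are $\theta^{-k(1+o(1))}$. Together with $u_{T_k}\to q$ locally uniformly (Lemma \ref{lem:blow}), this gives $u=|x|^{2+o(1)}$.

If $v-u=O(|x|^{2-\alpha})$, then $N_k\le\theta^{\alpha k/2}$ for large $k$. Proposition \ref{pr:camp}(a) gives $\max(N_{k-1},N_k)\le\frac54\max(N_k,N_{k+1})$ for large $k$. Choosing $\theta$ with $\theta^{\alpha/2}<\frac45$ and iterating, we obtain $N_k=0$ for all large $k$. \qed

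\subsection{Proof of Theorem \ref{th:dini}}

Let $\gamma_0:=\beta\gamma$. Fix $\theta\ll1$ and $\eps\ll1$, depending only on $d$, and take $\eps'$ from Lemma \ref{lem:chain}.

\step{1} We construct $A(u)$. Let $(T_k)$ be a $(\theta,\eps)$-chain for $u$ with $r(T_0)$ large and $[u_{T_k}-q]\to0$, and put $e_k:=\langle u_{T_k}\rangle$. By \eqref{U}, the optimal $\kappa$ in $D(T_k)$ is close to one. Lemma \ref{lem:single} gives $e_k\le\frac12e_{k+1}+CD(T_{k+1})^\beta$. As $(e_k)$ is bounded, $e_k\les\sum_{j>k}2^{k-j}D(T_j)^\beta$, and therefore
\begin{equation}\label{sum}
\sum_ke_k^\gamma\les\sum_kD(T_k)^{\gamma_0}.
\end{equation}
Let $A_k$ be the Hessian, in the original coordinates, of a polynomial realizing $e_k$. After rescaling by $T_k$ it equals $I+O(\eps)$. Comparing consecutive polynomials on $T_kB_1$ gives
\[
(1-Ce_{k+1})A_k\le A_{k+1}\le(1+Ce_{k+1})A_k .
\]
So $A_k$ converges to a positive definite matrix $A(u)$, and the ellipsoids $T_kB_1$ have bounded eccentricity. Since $[u_{T_k}-q]\to0$, we conclude that $\det A(u)=1$ and $u=q_{A(u)}+o(|x|^2)$. By Lemma \ref{lem:chain}, \eqref{sum} and \eqref{Dini}, we also obtain
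\begin{equation}\label{unif}
|\det T|^{-2/d}\,T^tA(u)T=\int\eta D^2u_T+o(1)\qquad\text{as }r(T)\to\infty,
\end{equation}
uniformly over those $u\in\cS$ which are $\eps'$-flat in $T$.

\step{2} We prove injectivity. Let $A(u)=A(v)=A$. Then $T_k:=\theta^{-k}A^{-1/2}$, for $k$ large, is a chain for both functions. By \eqref{sum}, $\tau_k:=(\langle u_{T_k}\rangle+\langle v_{T_k}\rangle)^\gamma$ is summable. Put $w:=v-u$, $N_k:=[w_{T_k}]$ and $H_k:=\langle w_{T_k}\rangle$. Then $N_k\to0$.

Apply Theorem \ref{th:harm} to $u_{T_{k+1}}$ and $v_{T_{k+1}}$, taking for $A_0,A_1$ the Hessians of their best quadratic approximations. If $P$ realizes $H_{k+1}$, then $\bar a:D^2(h-P)$ is constant. Hence $\sup_{B_{1/4}}|D^3h|\les\sup_{B_{1/2}}|h-P|\les H_{k+1}+\tau_{k+1}N_{k+1}$. By Taylor's formula and the choice of $\theta$,
\[
H_k\le\tfrac12H_{k+1}+C\tau_{k+1}N_{k+1}.
\]
The Hessians of the polynomials realizing $H_j$ tend to zero, and consecutive ones differ by $O(H_{j+1})$. Consequently
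\[
\sup_{j\ge k}N_j\les\sum_{j\ge k}H_j\les\Big(\sum_{j>k}\tau_j\Big)\sup_{j\ge k}N_j .
\]
For large $k$ this forces $N_j=0$ for all $j\ge k$.

\step{3} Fix $u\in\cS$ and let $T=RA(u)^{-1/2}$ with $R$ large. All solutions near $u$ are $\eps'$-flat in $T$, so \eqref{unif} shows that $A(\cdot)$ is continuous at $u$. Next apply \eqref{unif} to the ellipsoids of Theorem \ref{th:det}(ii), for one large $R$. They stay bounded when $A(u)$ does, so $A(\cdot)$ is proper. A continuous proper injection between Euclidean spaces of equal dimension is a homeomorphism, by invariance of domain. \qed

\section{Stationary measures}

We no longer assume \eqref{U}. For a function $g$ we write $N_g(x,r):=r^{-2}[g]_{B_r(x)}$.

\subsection{A Calder\'on--Zygmund estimate for differences}

\begin{proposition}\label{pr:CZ}
For every $p>d$ there is $\eps>0$ with the following property. Let $u,v\in\cS$ and $w:=v-u$. Assume that
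\[
\rho_0(x):=\inf\{r\ge1:\ N_{u-q}(x,s)\le\eps\text{ and }N_{v-q}(x,s)\le\eps\text{ for all }s\ge r\}
\]
is finite everywhere, and put $X(x):=\sup_{r\ge\rho_0(x)}N_w(x,r)$. Then for $R\ge\rho_0(0)$,
\[
\Big(\frac1{|B_R|}\int_{B_R}X^p\Big)^{1/p}\le C(d,p)\,\bar N,\qquad\bar N:=\sup_{r\ge R}N_w(0,r).
\]
\end{proposition}

\begin{proof}
Constants may depend on $p$. Define
\[
\rho(x):=\max\Big\{\inf_y\big(\rho_0(y)+|x-y|\big),\ |x|-R\Big\},\qquad Y(x):=\sup_{r\ge\rho(x)}N_w(x,r).
\]
The function $\rho$ is $1$-Lipschitz, $1\le\rho\le R+|x|$, and $\rho\le\rho_0$ on $B_R$. If $r\ge\rho_0(y)+|x-y|$, then $B_r(x)\subset B_{2r}(y)$. Hence $N_{u-q}(x,r),N_{v-q}(x,r)\le4\eps$ for all $r\ge\rho(x)$. In particular $Y$ is bounded. Moreover $X\le Y$ on $B_R$, and $Y\les\bar N$ outside $B_{2R}$.

With a Whitney partition of unity, choose a smooth $\tilde\rho$ with $c\rho\le\tilde\rho\le\rho$ and $|\nabla\tilde\rho|+\rho|D^2\tilde\rho|\les1$. Consider the linear operation
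\[
g\mapsto\tilde g,\qquad\tilde g(x):=\int\eta(z)\,g(x+\tilde\rho(x)z)\,dz .
\]
It fixes harmonic functions, by the mean value property, and $|D^2\tilde g(x)|\les\rho(x)^{-2}\sup_{B_{\rho(x)}(x)}|g|$. In particular $|D^2\tilde w|\les Y$.

Let $r\ge\rho(x)$. Theorem \ref{th:harm} on $B_{6r}(x)$ gives a harmonic $h$ with $|w-h|\les\eps^\gamma r^2Y(x)$ on $B_{3r}(x)$. We apply the operation to $w-h$ and note that $\tilde\rho\le2r$ on $B_r(x)$. This yields
\begin{equation}\label{cordes}
\sup_{B_r(x)}|w-\tilde w|\les\eps^\gamma r^2Y(x),\qquad|\Delta\tilde w(x)|\les\eps^\gamma Y(x),
\end{equation}
where for the second bound we took $r=\rho(x)$. By the first bound and the Sobolev--Poincar\'e inequality,
\[
N_w(x,r)\les\Big(r^{-d}\int_{B_r(x)}|D^2\tilde w|^d\Big)^{1/d}+\eps^\gamma Y(x).
\]
So $Y^d$ is at most a constant times the maximal function of $|D^2\tilde w|^d$. Recall that $|D^2\tilde w|\les\bar N$ outside $B_{2R}$, and note that $[\tilde w]_{B_{3R}}\le[w]_{B_{7R}}\les R^2\bar N$. The maximal inequality in $L^{p/d}$, the interior $W^{2,p}$ estimate for the Laplacian and \eqref{cordes} give
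\[
\int_{B_{3R}}Y^p\les R^d\bar N^p+\int_{B_{2R}}|D^2\tilde w|^p\les R^d\bar N^p+\int_{B_{3R}}|\Delta\tilde w|^p\les R^d\bar N^p+\eps^{\gamma p}\int_{B_{3R}}Y^p .
\]
For small $\eps$ the last term can be absorbed.
\end{proof}

\subsection{Solutions with stationary Hessian}

Let $\mu$ be as in Theorem \ref{th:erg}. For fixed $T$, the measure $\mu_T$ satisfies the same assumptions. We use the ergodic theorem in the following form \cite[Sec.~12.2]{DV}: if $\nu$ is a stationary random measure of finite intensity, then almost surely $\nu_R\rightharpoonup\kappa\,dx$ as $R\to\infty$, where $\kappa$ is an invariant random variable whose mean is the intensity. In particular $\mu_R\rightharpoonup dx$.

\begin{lemma}\label{lem:stat}
Let $A\in\cP$. On an extension of the probability space there is a random $u\in\cS(\mu)$ such that the pair $(\mu,u)$ is stationary and almost surely $u=q_A+o(|x|^2)$.
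\end{lemma}

\begin{proof}
We may take $A=I$. Fix a realization $\hat\mu$ for which $\hat\mu_R\rightharpoonup dx$ and the law of $\hat\mu(\cdot+z)$, with $z$ uniform in $B_L$, converges to the law of $\mu$. Almost every realization qualifies.

Let $u^L$ solve $\MA(u^L)=\hat\mu$ in $B_{2L}$ with boundary values $q$, and extend its restriction to $B_{3L/2}$ to a convex function on $\R^d$. By (F3), $(u^L)_L\to q$ on $B_{3/2}$. Let $\mathbb P_L$ be the law of $(\hat\mu(\cdot+z),u^L(\cdot+z))$. By Fubini's theorem, for every nonnegative $\zeta\in C_c(\R^d)$,
\[
\limsup_{L\to\infty}\E_L\int\zeta\Delta u\le d\int\zeta .
\]
Local bounds on $\Delta u$ give compactness of convex functions modulo affine ones. So a subsequence of $\mathbb P_L$ converges. Under the limit, $(\mu,u)$ is stationary, $\mu$ has the prescribed law, $\MA(u)=\mu$ by (F1), and $\Delta u$ has intensity at most $d$.

Apply the ergodic theorem to the measures $\partial_e^2u$. It gives $[u_R-q_{A'}]\to0$ for a random matrix $A'\ge0$ with $\E\tr A'\le d$. By (F1), $\det A'=1$. Hence $\tr A'\ge d$, with equality only for $A'=I$. Therefore $A'=I$ almost surely.
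\end{proof}

\subsection{Proof of Theorem \ref{th:erg}}

\step{1} We claim that every matrix in $\cP$ has a neighborhood $Q$ on which, almost surely, there is a continuous map $A\mapsto u_A\in\cS(\mu)$ with
\begin{equation}\label{family}
\sup_{A\in Q}\|u_A-q_A\|_R\to0\quad\text{as }R\to\infty,\qquad\text{where }\|g\|_R:=\sup_{r\ge R}N_g(0,r).
\end{equation}
After a linear change of variables, the matrix is $I$. Let $n:=\dim\cP$ and $p:=2n+2>d$, and take $\eps$ from Proposition \ref{pr:CZ}. Let $Q$ be a neighborhood of $I$ on which $[q_A-q]\le\eps/8$, identified with $[0,1]^n$ by a smooth chart. Let $Q_j$ be its dyadic grid of mesh $2^{-j}$. Two points of $Q_j$ are \emph{neighbors} if their coordinates differ by at most $2^{-j}$.

For dyadic $A$, choose $u_A$ by Lemma \ref{lem:stat}, conditionally independently given $\mu$. The resulting family is stationary. Let $X_{A,B}$ be the stationary field which Proposition \ref{pr:CZ} associates with $u_A,u_B$. Almost surely its $p$-th power has averages over $B_R$ with $\limsup\les|A-B|^p$. By truncation and dominated convergence,
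\[
\E X_{A,B}(0)^p\les|A-B|^p .
\]
The probability that $X_{A,B}(0)>2^{-j/2}$ for some neighbors in $Q_j$ is therefore $\les2^{jn-jp/2}=2^{-j}$. By the Borel--Cantelli lemma, almost surely, for all large $J$,
\begin{equation}\label{BC}
X_{A,B}(0)\le2^{-j/2}\quad\text{for all neighbors }A,B\in Q_j\text{ and all }j>J.
\end{equation}
Take such a $J$ with $2^{-J}+\sum_{j>J}2^{-j/2}\le\eps/8$. Then take $R\ge1$ with $\|u_A-q_A\|_R\le2^{-J}$ for the finitely many $A\in Q_J$. We show by induction on $j\ge J$ that
\begin{equation}\label{ind}
\|u_A-q\|_R\le\frac\eps4+\sum_{J<i\le j}2^{-i/2}\le\frac\eps2\qquad\text{for }A\in Q_j .
\end{equation}
This is clear for $j=J$. For $j>J$, a point $A\in Q_j$ has a neighbor $B$ that belongs to $Q_{j-1}$. Suppose that the radius $r:=\rho_0(0)$ of this pair exceeds $R$. By continuity in $r$ and \eqref{ind} for $B$, we then have $N_{u_A-q}(0,r)=\eps$. But \eqref{BC} gives $N_{u_A-q}(0,r)\le N_{u_B-q}(0,r)+2^{-j/2}\le\eps/2$. So $r\le R$, and \eqref{ind} for $A$ follows from \eqref{BC}.

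By \eqref{ind}, $\rho_0(0)\le R$ for every dyadic pair. Thus \eqref{BC} gives $\|u_A-u_B\|_R\le2^{-j/2}$ for neighbors in $Q_j$, $j>J$. By Kolmogorov's chaining argument, $A\mapsto u_A$ is uniformly continuous for $\|\cdot\|_R$. It extends to a continuous map $Q\to\cS$ with $\sup_Q\|u_A-q_A\|_R\les2^{-J/2}$. Since $J$ can be taken arbitrarily large, \eqref{family} follows.

\step{2} Cover $\cP$ by the interiors of countably many such $Q$. Fix a realization for which all the families exist and $\mu_R\rightharpoonup dx$. The existence assertion then holds for every $A\in\cP$.

Let $v\in\cS$ with $v=O(|x|^2)$. The functions $v_R$, $R\ge1$, are locally bounded. By (F1) and (F5), all their limit points as $R\to\infty$ are of the form $q_A$ with $A\in\cP$. Choose $R_i\to\infty$ with $v_{R_i}\to q_{A_*}$. Put $T^i:=R_iA_*^{-1/2}$, and take a family $(u_A)$ defined near $A_*$.

By \eqref{family}, the trace-free part of $\int\eta D^2(u_A-v)_{T^i}$ converges, uniformly in $A$, to the trace-free part of $A_*^{-1/2}AA_*^{-1/2}$. Near $A_*$, the limit is a diffeomorphism from $\cP$ into the trace-free symmetric matrices, and it vanishes at $A_*$. Brouwer's theorem therefore gives $A_i\to A_*$ such that $\int\eta D^2(u_{A_i}-v)_{T^i}$ is a multiple of $I$.

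Now take $\theta$ and $\eps$ as in Proposition \ref{pr:camp}. For large $i$, \eqref{family} shows that $(\theta^{-k}T^i)_{k\ge0}$ is a $(\theta,\eps)$-chain for $u_{A_i}$, and that $N_0\le\eps$. The last hypothesis of Proposition \ref{pr:camp}(b) also holds for large $i$, by \eqref{family} and because all limit points of $v_R$ are quadratic. Hence $v=u_{A_i}$. Comparing blow-downs gives $A_i=A_*$. So $v=u_{A_*}$, which proves both the classification and the uniqueness. \qed

\section{Applications and examples}\label{sec:ex}

\subsection{Proof of Corollary \ref{cor}}

Write $\omega_k:=2\pi M^tk$ and $f_y(x):=F(y+Mx)$ for $y\in\T^m$.

\step{1} We check \eqref{U} and \eqref{Dini} for $f_y$, uniformly in $y$. The $k$-th mode of $f_y(Tx)$ has frequency $\xi=T^t\omega_k$, and $|\xi|\ge r(T)|\omega_k|$. Its integral against a Lipschitz test function is $O(|\hat F(k)|/|\xi|)$. Dominated convergence gives \eqref{U}. On $B_1$ the same mode is within $|\hat F(k)||\xi|$ of a constant. Hence
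\[
D(T)\les\sum_{k\ne0}|\hat F(k)|\min\big(|T^t\omega_k|,|T^t\omega_k|^{-1}\big).
\]
The map $\omega\mapsto|T^t\omega|$ is the support function of $TB_1$. So it at least doubles at each step of a sequence as in \eqref{Dini}, and
\[
\sum_jD(T_j)^{\gamma_0}\les\sum_{k\ne0}|\hat F(k)|^{\gamma_0}\min\big(1,(r(T_0)|\omega_k|)^{-\gamma_0}\big)\to0 .
\]

\step{2} Fix $A\in\cP$. By Theorem \ref{th:dini} there is a unique $u^y\in\cS(f_y)$ with $A(u^y)=A$. It is smooth by Lemma \ref{lem:sec}(a) and (F4). Put $\Psi(y):=D^2u^y(0)$. Uniqueness gives $D^2u^y(x)=\Psi(y+Mx)$.

We claim that $\Psi$ is continuous. By Step 1, \eqref{unif} is uniform in $y$. So the ellipsoids of a fixed large inradius on which the $u^y$ are balanced stay bounded, and $\{u^y\}$ is precompact by Lemma \ref{lem:sec}(c). Suppose that $y_i\to y$ and $u^{y_i}\to u$. Then $u\in\cS(f_y)$. Apply \eqref{unif} to $u^{y_i}$ with $T=RA(u)^{-1/2}$, and let first $i\to\infty$ and then $R\to\infty$. This gives $A(u)=A$, so $u=u^y$. By (F4), $\Psi(y_i)\to\Psi(y)$.

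Since $M\R^d$ is equidistributed in $\T^m$, the mean of $\Psi$ is $A$, and $\hat\Psi(k)$ is the Bohr coefficient of $D^2u^0$ at the frequency $\omega_k$. As $D^2u^0$ is symmetric and curl free, $\hat\Psi(k)$ is a multiple of $\omega_k\otimes\omega_k$ for every $k\ne0$. We call continuous symmetric matrix fields with this property \emph{Hessian fields}.

\step{3} We show that $\Psi$ is smooth. Constants may now depend on $\Psi$. Every Hessian field $\Phi$ satisfies $\int\det\Phi=\det\int\Phi$. To see this for a trigonometric polynomial, expand the determinant into mixed discriminants. A term whose nonzero frequencies sum to zero contains matrices $\omega_k\otimes\omega_k$ with linearly dependent $\omega_k$, so it vanishes. The general case follows by approximation.

Apply this to $\Phi+tZ$, where $\Phi$ is positive definite and $Z$ is a Hessian field of mean zero. The coefficient of $t^2$ gives an identity of Miranda--Talenti type:
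\begin{equation}\label{MT}
\int\det\Phi\,\tr\big((\Phi^{-1}Z)^2\big)=\int\det\Phi\,\big(\tr\Phi^{-1}Z\big)^2 .
\end{equation}

Let $V_n$ be the Fourier multiplier $\chi(k/n)$, where $\chi\in C_c^\infty(B_2)$ is even and equals one on $B_1$. Put $\Psi_n:=V_n\Psi$ and $Z_n:=\Psi-\Psi_n$. Since $\Psi$ is continuous, $\|Z_n\|_\infty=o(1)$ and $\|\nabla\Psi_n\|_\infty=o(n)$. With $n':=2dn$, apply $1-V_{n'}$ to
\[
F=\det\Psi=\det\Psi_n+\cof\Psi_n:Z_n+O(|Z_n|^2).
\]
This operator annihilates $\det\Psi_n$ and maps $Z_n$ to $Z_{n'}$. Its commutator with multiplication by $\cof\Psi_n$ has norm $\les\|\nabla\Psi_n\|_\infty/n=o(1)$ on $L^2$. By \eqref{MT} with $\Phi=\Psi_n$, for large $n$,
\[
\|Z_{n'}\|_2\les\|\cof\Psi_n:Z_{n'}\|_2\le\|F-V_{n'}F\|_2+o(1)\|Z_n\|_2 .
\]
Along $n=(2d)^j$, it follows that $\|Z_n\|_2$ decays faster than every power of $n$. So $\Psi_A:=\Psi$ is smooth. By Theorem \ref{th:dini}, every solution corresponds to some $A$.

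Under the Diophantine condition, $\hat\varphi_A(k):=-\tr\hat\Psi(k)/|\omega_k|^2$ for $k\neq0$ defines a smooth function on $\T^m$. The Hessian of $q_A(x)+\varphi_A(Mx)$ is $\Psi(Mx)$, which proves \eqref{qp}. \qed

\subsection{The examples of Remark \ref{rem}}

\emph{The Poisson process.} Fix an integer $K$. Let $V$ be dyadic, $r(T)\ge1$ and $V\le|\det T|\le2V$, so that $|T|\le2V$. Cover $B_K$ by grid cubes of side $V^{-1/(2d)}$. Their images under $T$ are parallelepipeds of volume $\sim V^{1/2}$ in $B_{CKV}$. After rounding the vertices to a polynomially fine grid, each of them lies between two members of a deterministic family of $O_K(V^C)$ parallelepipeds, whose volumes differ by at most one.

By Chernoff's bound and the Borel--Cantelli lemma, almost surely and for large $V$, the number of points in each of these sets is its volume times $1+O(V^{-1/8})$. So $\mu_T-dx$ is $O(|\det T|^{-c})$ when tested with $1$-Lipschitz functions supported in $B_K$. This gives \eqref{U} and \eqref{Dini}.

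\medskip
\emph{Balls do not suffice in \eqref{U}.} In the plane consider
\[
u(x):=\inf_{s>|x_2|}\Big(\frac{s^3}6+\frac{x_1^2}{2s}\Big)=
\begin{cases}\dfrac{|x_2|^3}6+\dfrac{x_1^2}{2|x_2|}&\text{if }x_2^2>|x_1|,\\[2ex]
\frac23|x_1|^{3/2}&\text{otherwise.}\end{cases}
\]
This function is convex and $C^1$, and $\MA(u)$ is the Lebesgue measure restricted to $\{x_2^2>|x_1|\}$. Its average over $B_R$ is $1+O(R^{-1/2})$. Yet $u$ grows cubically, in contrast with Theorem \ref{th:det}(iii).

\medskip
\emph{Almost periodicity does not suffice in Theorem \ref{th:dini}.} Let $A_n:=\operatorname{diag}(n,\frac1n,1,\dots,1)$. Starting from $u_1=q$, we construct smooth uniformly convex functions $u_n=q_{A_n}+\varphi_n$ with $\varphi_n$ periodic. Then $f_n:=\det D^2u_n$ is periodic with mean one.

Let $A(s)$ be a smooth path in $\cP$, equal to $A_n$ for $s\le1$ and to $A_{n+1}$ for $s\ge2$. By the periodic case of Corollary \ref{cor}, there is a unique periodic $\varphi^s$, with the same mean as $\varphi_n$, such that $q_{A(s)}+\varphi^s\in\cS(f_n)$. It is smooth in $s$ by the implicit function theorem. Put
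\[
\tilde u(x):=q_{A(s)}(x)+\varphi^s(x),\qquad s=\delta\log|x| .
\]
For small $\delta$ this function is uniformly convex, and $\det D^2\tilde u-f_n$ is compactly supported and $O_{n,k}(\delta)$ in every $C^k$. The function $\tilde u-q_{A_{n+1}}-\varphi^2$ has compact support. We periodize it with a large multiple of the previous period, and add $q_{A_{n+1}}+\varphi^2$ to obtain $u_{n+1}$.

Then $u_{n+1}=u_n$ on the ball of radius $R_n:=e^{1/\delta}$. Choose $\delta$ so small that $\|f_{n+1}-f_n\|_{C^n}\le2^{-n-1}$, $n\sup|\varphi_n|\le R_n^2$ and $R_n\ge2R_{n-1}$. The limit $f:=\lim f_n$ is smooth and almost periodic, with $\frac12\le f\le\frac32$. The solution $u:=\lim u_n\in\cS(f)$ satisfies $|u-q_{A_n}|\le R_n^2/n$ on $\partial B_{R_n}$. Hence
\[
\liminf_{|x|\to\infty}\frac{u(x)}{|x|^2}=0,\qquad\limsup_{|x|\to\infty}\frac{u(x)}{|x|^2}=\infty .
\]

\begin{thebibliography}{99}\small
\bibitem{AD} S.~Armstrong and J.-P.~Daniel, \emph{Calder\'on--Zygmund estimates for stochastic homogenization}, J. Funct. Anal. 270 (2016).
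\bibitem{AL} M.~Avellaneda and F.-H.~Lin, \emph{Un th\'eor\`eme de Liouville pour des \'equations elliptiques \`a coefficients p\'eriodiques}, C. R. Acad. Sci. Paris 309 (1989).
\bibitem{BLZ} J.~Bao, H.~Li and L.~Zhang, \emph{Monge-Amp\`ere equation on exterior domains}, Calc. Var. PDE 52 (2015).
\bibitem{Caf} L.~Caffarelli, \emph{Interior $W^{2,p}$ estimates for solutions of the Monge-Amp\`ere equation}, Ann. of Math. 131 (1990).
\bibitem{CG} L.~Caffarelli and C.~Guti\'errez, \emph{Properties of the solutions of the linearized Monge-Amp\`ere equation}, Amer. J. Math. 119 (1997).
\bibitem{CL03} L.~Caffarelli and Y.Y.~Li, \emph{An extension to a theorem of J\"orgens, Calabi, and Pogorelov}, Comm. Pure Appl. Math. 56 (2003).
\bibitem{CL04} L.~Caffarelli and Y.Y.~Li, \emph{A Liouville theorem for solutions of the Monge-Amp\`ere equation with periodic data}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 21 (2004).
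\bibitem{CNS} L.~Caffarelli, L.~Nirenberg and J.~Spruck, \emph{The Dirichlet problem for nonlinear second-order elliptic equations I}, Comm. Pure Appl. Math. 37 (1984).
\bibitem{Ca} E.~Calabi, \emph{Improper affine hyperspheres of convex type and a generalization of a theorem by K.~J\"orgens}, Michigan Math. J. 5 (1958).
\bibitem{CW} K.-S.~Chou and X.-J.~Wang, \emph{Entire solutions of the Monge-Amp\`ere equation}, Comm. Pure Appl. Math. 49 (1996).
\bibitem{DV} D.~Daley and D.~Vere-Jones, \emph{An introduction to the theory of point processes}, vol.~II, 2nd ed., Springer, 2008.
\bibitem{Fi} A.~Figalli, \emph{The Monge-Amp\`ere equation and its applications}, EMS, 2017.
\bibitem{GT} D.~Gilbarg and N.~Trudinger, \emph{Elliptic partial differential equations of second order}, Springer, 2001.
\bibitem{GNO} A.~Gloria, S.~Neukamm and F.~Otto, \emph{A regularity theory for random elliptic operators}, Milan J. Math. 88 (2020).
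\bibitem{GHO} M.~Goldman, M.~Huesmann and F.~Otto, \emph{Quantitative linearization results for the Monge-Amp\`ere equation}, Comm. Pure Appl. Math. 74 (2021).
\bibitem{GO} M.~Goldman and F.~Otto, \emph{A variational proof of partial regularity for optimal transportation maps}, Ann. Sci. \'Ec. Norm. Sup\'er. 53 (2020).
\bibitem{Gu} C.~Guti\'errez, \emph{The Monge-Amp\`ere equation}, 2nd ed., Birkh\"auser, 2016.
\bibitem{HS} M.~Huesmann and K.-T.~Sturm, \emph{Optimal transport from Lebesgue to Poisson}, Ann. Probab. 41 (2013).
\bibitem{JLTT} T.~Jin, Y.Y.~Li, H.V.~Tran and X.~Tu, \emph{A Liouville theorem for convex functions with periodic Monge-Amp\`ere measure}, preprint (2025).
\bibitem{Jo} K.~J\"orgens, \emph{\"Uber die L\"osungen der Differentialgleichung $rt-s^2=1$}, Math. Ann. 127 (1954).
\bibitem{Li} Y.Y.~Li, \emph{Some existence results for fully nonlinear elliptic equations of Monge-Amp\`ere type}, Comm. Pure Appl. Math. 43 (1990).
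\bibitem{LL} Y.Y.~Li and S.~Lu, \emph{Monge-Amp\`ere equation with bounded periodic data}, Anal. Theory Appl. 38 (2022).
\bibitem{Ma} D.~Maldonado, \emph{The Monge-Amp\`ere quasi-metric structure admits a Sobolev inequality}, Math. Res. Lett. 20 (2013).
\bibitem{Mo} J.~Moser, \emph{A new proof of De Giorgi's theorem concerning the regularity problem for elliptic differential equations}, Comm. Pure Appl. Math. 13 (1960).
\bibitem{Po} A.V.~Pogorelov, \emph{On the improper convex affine hyperspheres}, Geom. Dedicata 1 (1972).
\bibitem{Si} L.~Simon, \emph{Isolated singularities of extrema of geometric variational problems}, Lecture Notes in Math. 1161, Springer, 1985.
\bibitem{TZ} E.~Teixeira and L.~Zhang, \emph{Global Monge-Amp\`ere equation with asymptotically periodic data}, Indiana Univ. Math. J. 65 (2016).
\end{thebibliography}
\end{document}
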